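\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper,margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\Xx}{\mathscr{X}}
\newcommand{\Yy}{\mathscr{Y}}
\newcommand{\Zz}{\mathscr{Z}}
\newcommand{\Pp}{\mathscr{P}}
\newcommand{\Ff}{\mathscr{F}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\et}{{\rm \acute{e}t}}
\newcommand{\CCt}{{\CC(\!(t)\!)}}
\newcommand{\ddb}{i\partial\bar\partial}

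\title[A Lefschetz principle for rigid analytic spaces]{A Lefschetz principle for rigid analytic spaces\\ with projective reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth proper rigid analytic space with projective reduction over the completed field of Puiseux series or over the Novikov field. We construct a compact K\"ahler manifold $M$ and a bijection from the points of $X$ to $M$ which matches the closed analytic subsets of $X^n$ with those of $M^n$, for all $n$. The two spaces have the same Hodge numbers and profinite fundamental group, and $M$ represents the fiber of the Betti realization of Achinger and Talpo whenever the latter is defined. As an application, we prove the Beauville--Bogomolov decomposition theorem for such rigid spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic zero with the cardinality of the continuum. A variety over $K$ is a complex variety in disguise: one picks an isomorphism $\iota\colon K\to\CC$ and applies it to the equations. This is why theorems proved with K\"ahler metrics hold over $K$. For rigid analytic spaces the argument breaks down, because they are glued by power series and $\iota$ is not continuous.

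Achinger and Talpo \cite{AT} showed that the topology survives. To a smooth rigid space $Y$ over $\CCt$ they attach a homotopy type $\Psi_{\rm rig}(Y)$ over the circle, whose fiber $\widetilde\Psi_{\rm rig}(Y)$ plays the role of the missing complex manifold. In this paper we construct the manifold itself, together with all of its subvarieties. We do so for proper spaces with \emph{projective reduction}, that is, spaces having a formal model with projective special fiber. Li \cite{Li} proposed this condition as the non-archimedean analog of being K\"ahler.

Throughout, we fix a divisible group $\ZZ\subseteq\Gamma\subseteq\RR$ and put
\[
 K=\Big\{\sum_{j\geq 0} a_jt^{\gamma_j}\ :\ a_j\in\CC,\ \gamma_j\in\Gamma,\ \gamma_j\to+\infty\Big\}.
\]
This field is complete and algebraically closed. For $\Gamma=\QQ$ it is the completed algebraic closure of $\CCt$, and for $\Gamma=\RR$ it is the Novikov field of mirror symmetry.

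\subsection{Motivating example}

Let $u,v\in 1+t\CC[\![t]\!]$ be multiplicatively independent, and let $X$ be the quotient of $(\mathbf{G}_m^2)_{\rm an}$ by the lattice generated by $(t,u)$ and $(v,t)$. This surface is not algebraic, but it has a model whose special fiber is a product of two nodal cubics. Replacing $t,u,v$ by complex numbers close to $0,1,1$ gives a complex torus $M$. For a careless choice, $M$ acquires curves which $X$ does not have. If the three numbers are chosen to be ``exactly as generic'' as $(t,u,v)$, one expects $M$ and $X$ to have the same geometry. There is no natural map between them, so a comparison has to match their points one at a time.

In general, the period matrix will be replaced by a versal deformation of the special fiber, and the matching will be done by a back-and-forth argument.

\subsection{The comparison theorem}

\begin{thm}\label{thm:main}
Let $X$ be a smooth, proper, connected rigid analytic space over $K$ with projective reduction. There exist a compact K\"ahler manifold $M$, a field isomorphism $\iota\colon K\to\CC$, and a bijection $\sigma\colon X(K)\to M$ with the following properties.

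\begin{enumerate}
\item (Analytic subsets) For all $n,m\geq0$, the bijection
\[
 \sigma^n\times\iota^m\colon\ \big(X^n\times(\PP^1)^m\big)(K)\longrightarrow M^n\times\PP^1(\CC)^m
\]
induces a bijection $Z\mapsto\sigma(Z)$ between the closed analytic subsets of the two sides.

\item (Hodge numbers) Such a subset $Z$ is smooth if and only if $\sigma(Z)$ is, and in that case the two have the same Hodge numbers. Moreover, $X$ and $M$ have the same plurigenera.

\item (\'Etale comparison) If $Z$ is smooth and connected, for instance $Z=X$, then $\pi_1^\et(Z)$ is isomorphic to the profinite completion of $\pi_1(\sigma(Z))$.

\item (Betti comparison) If $X=Y_K$ for a smooth proper rigid space $Y$ over $\CCt$, then $M$ is homotopy equivalent to $\widetilde\Psi_{\rm rig}(Y)$.
\end{enumerate}
\end{thm}

Property (1) says that $X$ and $M$ are isomorphic as Zariski geometries in the sense of \cite{HZ}. Any statement about subvarieties, correspondences, automorphisms or meromorphic functions therefore holds for $X$ exactly when it holds for $M$. As in the algebraic case, neither $\sigma$ nor $M$ is canonical, but the deformation class of $M$ is.

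Property (4) answers the question in \cite[\S1]{Ach} on the restrictions which projective reduction imposes on the Betti realization: its fiber obeys all the restrictions satisfied by compact K\"ahler manifolds.

\subsection{Spaces with trivial canonical class}

The principle gives access to theorems whose only known proofs are transcendental. We illustrate this with the decomposition theorem, which rests on Yau's solution of the Calabi conjecture. An \emph{abeloid variety} is a smooth, proper, connected rigid group.

\begin{thm}\label{thm:BB}
Let $X$ be as in Theorem~\ref{thm:main}, and suppose that $\omega_X$ is torsion. Then there is a finite \'etale surjection
\[
 A\times Y_1\times\dots\times Y_r\longrightarrow X,
\]
where $A$ is an abeloid variety, and each $Y_j$ is smooth, proper and connected, has trivial \'etale fundamental group, and is of one of the following types.
\begin{enumerate}
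\item (Calabi--Yau) $\dim Y_j\geq3$, $\omega_{Y_j}$ is trivial, and $H^0(Y_j,\Omega^p)=0$ for $0<p<\dim Y_j$.
\item (Symplectic) $H^0(Y_j,\Omega^2)$ is spanned by an everywhere non-degenerate form.
\end{enumerate}
\end{thm}

\subsection{Comparison with other work}

The analogy between projective reduction and the K\"ahler condition was developed by Li \cite{Li} and by Hansen and Li \cite{HL}. Achinger \cite{Ach} proved Hodge symmetry in residue characteristic zero over discretely valued fields. Petrov \cite{Pet} disproved it over $p$-adic fields, so Theorem~\ref{thm:main} has no $p$-adic analog.

Spreading out a rigid space by means of a versal deformation is an idea of Conrad and Gabber (see \cite[\S13]{BMS}). We use a convergent version of it. That compactness of cycle spaces makes a K\"ahler manifold saturated in a countable language is due to Moosa \cite{Moo}, and Moosa and Starchenko \cite{MS} studied such manifolds over non-archimedean real closed fields. We adapt this idea to a family which is not K\"ahler, and to a rigid analytic fiber.

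We also need the smooth fibers near a singular projective fiber to be K\"ahler. This is classical when the central fiber is smooth \cite{KS}. Bingener \cite{Bin} proved it when $H^2(X_0,\RR)\to H^2(X_0,\cO)$ is onto, which fails in the example above. For semistable families, Chen \cite{Che} proved the $\partial\bar\partial$-lemma on nearby fibers. We supply a proof of what we need, using Kato--Nakayama spaces.

\subsection{Outline of the paper}

In Section~\ref{s:spread} we realize a proper rigid space as a fiber of a complex analytic family, and compare its invariants with those of the general complex fiber. Projectivity is not needed there. In Section~\ref{s:kahler} we find K\"ahler fibers. Section~\ref{s:comparison} contains the construction of $\sigma$, and Section~\ref{s:appl} the applications and two open questions.

\medskip
\noindent{\bf Notations.} Complex spaces are Hausdorff, finite-dimensional and countable at infinity. Closed analytic subsets carry the reduced structure. A \emph{general} point of an irreducible complex space is one outside a proper closed analytic subset, and a \emph{very general} point is one outside countably many such subsets. We write $\cont$ for the cardinality of the continuum, so that $|K|=\cont$.

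\section{Spreading out}\label{s:spread}

\subsection{Points with values in $K$}

For a complex space $Y$, let $Y(K)$ be the set of pairs formed by a point $y\in Y$, called the \emph{center}, and a local $\CC$-algebra homomorphism $\cO_{Y,y}\to\cO_K$. In a chart $Y\subseteq\CC^m$, these are the points of $K^m$ infinitely close to some $y\in Y$ at which the Taylor series of the equations of $Y$ vanish.

Let $R\subseteq K$ be the field of series with real coefficients. It is real closed, and it is stable under substitution of infinitesimals into power series. By \cite[\S2]{DMM}, it is therefore an elementary extension of $\RR_{\rm an}$, the o-minimal structure given by the real field with restricted analytic functions. A compact subanalytic set $B\subseteq Y$ is definable in $\RR_{\rm an}$ by means of finitely many charts. Its $R$-points form a subset of $Y(K)$ which contains every point whose center is interior to $B$. Thus a first-order statement about holomorphic maps and analytic subsets, with variables ranging over such sets $B$, holds over $\CC$ if and only if it holds over $K$. We call this \emph{transfer}.

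A subset $E\subseteq Y$ is \emph{constructible} if it is a finite Boolean combination of closed analytic subsets. The same combination defines $E(K)\subseteq Y(K)$. If $p$ is a proper holomorphic map, then $p(E)$ is constructible by the Chevalley--Remmert theorem \cite[Ch.~V]{Loj}, and $p(E)(K)=p(E(K))$ by transfer.

A point $\tau\in S(K)$ with center $0$ is \emph{generic} if $\cO_{S,0}\to\cO_K$ is injective. In this case we take $S$ to be reduced and irreducible, and we allow ourselves to shrink it around $0$. Every $K$-point of a complex space is a generic point of a unique germ of a subspace, its \emph{locus}.

\begin{lemma}\label{lem:generic}
Let $\tau\in S(K)$ be generic. Consider a condition on $s\in S$ which is built from constructible subsets of fiber products of spaces proper over $S$, using Boolean operations and quantifiers over the fibers at $s$. It holds for $\tau$ if and only if it holds for general $s\in S$.
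\end{lemma}

\begin{proof}
By the above, the condition defines a constructible set $E\subseteq S$, and it holds for $\tau$ if and only if $\tau\in E(K)$. Either $E$ or its complement lies in a proper closed analytic subset. Such a subset is nowhere dense, so it does not contain $\tau$.
\end{proof}

\subsection{Rigid fibers of complex families}

Let $\Yy\to T$ be proper and let $\tau\in T(K)$ have center $0$. Suppose that the central fiber $Y_0$ is \emph{algebraic}, meaning that it is the analytification of a proper scheme. Then so is each of its infinitesimal neighborhoods, by \cite[7.3]{Ar70} and \cite[III.3.6]{Knu}. For every $N$, the map $\cO_{T,0}\to\cO_K/t^N$ kills a power of the maximal ideal, so base change yields a proper scheme over $\cO_K/t^N$. These schemes form a formal $\cO_K$-scheme, whose rigid generic fiber we denote by $\Yy_\tau$.

The $K$-points of $\Yy_\tau$ are the points of $\Yy(K)$ above $\tau$. The construction commutes with base change and fiber products. By GAGA, it also applies to closed subspaces, finite morphisms and coherent sheaves. If $Y_0$ is projective, then $\Yy_\tau$ has projective reduction.

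\begin{prop}\label{prop:spread}\mbox{}
\begin{enumerate}[(a)]
\item Every proper admissible formal $\cO_K$-scheme $\mathfrak X$ arises in this way from a proper flat family $\Xx\to S$ and a generic point $\tau\in S(K)$.
\item Let $Z\subseteq\Yy_\tau$ be a closed analytic subset. There exist a map $T'\to T$, a generic point $\tau'\in T'(K)$ above $\tau$, and a closed subspace $\Zz\subseteq\Yy\times_TT'$ such that $\Zz_{\tau'}=Z$.
\end{enumerate}
\end{prop}

\begin{proof}
The ring $\cO_K/t^N$ is the filtered union of its finite local $\CC$-subalgebras. Finitely presented schemes over it, their morphisms, and their flatness therefore descend to such subalgebras.

(a) The special fiber of $\mathfrak X$ is a compact complex space, so it has a versal deformation $\Xx\to(S,0)$ \cite{Gra,FK}. Suppose that we have found $\tau_N\colon\cO_{S,0}\to\cO_K/t^N$ and an isomorphism $\tau_N^*\Xx\simeq\mathfrak X/t^N$. Descend $\mathfrak X/t^{N+1}$ to a flat scheme over a finite subalgebra $A'\subseteq\cO_K/t^{N+1}$. Enlarge $A'$ until $\tau_N$ and the isomorphism are defined over its image $A\subseteq\cO_K/t^N$. Versality lifts both along the surjection $A'\to A$. In the limit we obtain $\tau\in S(K)$, and we replace $S$ by its locus.

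(b) The closure of $Z$ in the formal model is flat and topologically finitely presented over $\cO_K$. Its reductions modulo $t^N$ descend to flat closed subschemes over finite subalgebras. They define a $K$-point $\tau'$ of the relative Douady space of $\Yy\to T$ \cite{Pou}. Take for $T'$ the locus of $\tau'$.
\end{proof}

\begin{defin}
A \emph{spread} of a reduced proper rigid space $X$ consists of a proper map $f\colon\Xx\to S$ with $\Xx$ reduced and algebraic central fiber, a generic point $\tau\in S(K)$, and an isomorphism $\Xx_\tau\simeq X$. We call it \emph{projective} if the central fiber is.
\end{defin}

Replacing $\Xx$ by its reduction does not change a rigid fiber which is already reduced. So spreads exist, and projective spreads exist when $X$ has projective reduction. We write $X_s$ for the fiber over $s\in S$. It is reduced for general $s$.

\subsection{The general fiber}

\begin{lemma}\label{lem:fiber}
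Let $(f\colon\Xx\to S,\tau)$ be a spread of $X$, and let $\Ff$ be a coherent sheaf on $\Xx$.
\begin{enumerate}[(a)]
\item $X$ is smooth of pure dimension $d$ if and only if the general $X_s$ is.
\item $h^q(X,\Ff_\tau)=h^q(X_s,\Ff_s)$ for general $s$.
\item Suppose that $X$ is smooth and $h^0(X,\Ff_\tau)=1$. A generator of $H^0(X,\Ff_\tau)$ vanishes nowhere if and only if the same holds for general $X_s$. For $\Ff=\Omega^2_{\Xx/S}$, the same is true of being everywhere non-degenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The fiber dimension of a coherent sheaf at a point, complex or $K$-valued, is read off from the rank of a presentation matrix. By Lemma~\ref{lem:generic}, the sheaf $\Omega^1_{\Xx/S}$ has fiber dimension $d$ everywhere on $X$ if and only if it does on the general $X_s$. For a reduced space, this means being smooth of dimension $d$.

(b) By Hironaka's flattening theorem \cite{Hir}, there is a proper modification $S'\to S$ such that the pull-back of $\Ff$ has an $S'$-flat quotient $\Ff'$, with kernel supported over a proper analytic subset of $S$. The point $\tau$ lifts to some $\tau'\in S'(K)$. The kernel has zero fibers at all points above $\tau'$, so $\Ff'_{\tau'}=\Ff_\tau$.

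Near the center of $\tau'$, there is a bounded complex $P$ of finite free $\cO_{S'}$-modules which computes the cohomology of $\Ff'$ after any base change \cite{KV}. By GAGA and flatness, $P\otimes\cO_K/t^N$ computes the cohomology over $\cO_K/t^N$, compatibly in $N$. Hence $P\otimes_{\tau'}K$ computes $H^*(X,\Ff_\tau)$. The constructible set of those $s'$ for which $h^q(P(s'))$ differs from the general value of $h^q(X_s,\Ff_s)$ lies over a proper analytic subset of $S$. So it does not contain $\tau'$.

(c) By (b) and generic base change, $f_*\Ff$ has generic rank one. Choose a non-torsion germ $\theta\in(f_*\Ff)_0$. The points where $\theta$ vanishes, or is degenerate, form a constructible set. By Lemma~\ref{lem:generic}, $\theta$ is not identically zero on $X$, so it generates $H^0(X,\Ff_\tau)$. The same lemma gives the assertion.
\end{proof}

From now on in this section, $X$ is smooth, proper and connected. By Lemma~\ref{lem:fiber}, any spread of $X$ has a smooth dense Zariski open subset $S^\circ\subseteq S$ over which $f$ is a submersion with connected fibers. Since $S^\circ$ is connected, these fibers are deformation equivalent.

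\subsection{Coverings and the Betti realization}

\begin{prop}\label{prop:covers}
Let $(\Xx\to S,\tau)$ be a spread of $X$, and let $G$ be a finite group.
\begin{enumerate}[(a)]
\item Let $X'\to X$ be a connected \'etale $G$-cover, with any spread $(\Xx'\to S',\tau')$. Then $X'_{s'}$ is a $G$-cover of $X_s$ for some $s'\in S'^\circ$ and $s\in S^\circ$.
\item Let $M'$ be a connected $G$-cover of some $X_s$ with $s\in S^\circ$. There is a connected \'etale $G$-cover $X'\to X$ with a spread whose general fiber is deformation equivalent to $M'$. This spread is projective if the given one is.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Pull both families back to the locus $T$ of $(\tau,\tau')$ in $S\times S'$. By Proposition~\ref{prop:spread}(b), after changing $T$ we may assume that the graphs of $X'\to X$ and of the elements of $G$ extend to closed subspaces over $T$. Consider the following condition on a point of $T$: it maps to $S^\circ\times S'^\circ$, and the fibers of these subspaces are the graphs of a free action of $G$ and of its quotient map. It holds at the generic point, hence at a general point. To conclude, note that a map of manifolds with analytic graph is holomorphic, and that a holomorphic bijection of manifolds is an isomorphism.

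(b) The pairs formed by a point $x\in f^{-1}(S^\circ)$ and a surjection $\pi_1(X_{f(x)},x)\to G$ make up a finite covering space of $f^{-1}(S^\circ)$. Let $T^\circ$ be a connected component containing $M'$. Pointed covers have no automorphisms, so there is a universal $G$-cover $\Yy^\circ\to\Xx\times_ST^\circ$. By the Grauert--Remmert extension theorem \cite{DG}, these covers extend to finite maps $T\to\Xx$ and $\Yy\to\Xx\times_ST$ with $T$ and $\Yy$ normal. The action of $G$ extends too.

The map $T\to S$ is proper and surjective, so $\tau$ lifts to some $\tau'\in T(K)$, which lies in $T^\circ(K)$. Put $X'=\Yy_{\tau'}$. It is finite over $X$. By transfer, its structure sheaf has constant rank $|G|$ over $X$, its relative differentials vanish, and $G$ acts simply transitively on the fibers. So $X'\to X$ is an \'etale $G$-cover. Restricting $\Yy$ to the locus of $\tau'$ gives a spread of $X'$. Its central fiber is finite over that of $\Xx$, and its general fibers belong to the family $\Yy^\circ\to T^\circ$. Finally, $X'$ is connected by Lemma~\ref{lem:fiber}(b).
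\end{proof}

For trivial $G$, part (a) shows that the deformation class of the general fiber does not depend on the spread. We call it the \emph{complex type} of $X$.

\begin{cor}\label{cor:pi1}
If $M$ belongs to the complex type of $X$, then $\pi_1^\et(X)\simeq\widehat\pi_1(M)$.
\end{cor}

\begin{proof}
The two profinite groups have the same finite quotients, and the second is finitely generated. Such groups are isomorphic \cite[\S16.10]{FJ}.
\end{proof}

\begin{prop}\label{prop:betti}
Suppose that $X=Y_K$, with $Y$ smooth and proper over $\CCt$. Let $\mathfrak Y$ be a regular formal model of $Y$ whose reduced special fiber has simple normal crossings. Then the fiber of the Kato--Nakayama space $\mathfrak Y_{0,\log}\to\mathbf S^1$ is homeomorphic to the members of the complex type of $X$.
\end{prop}

\begin{proof}
The proof of Proposition~\ref{prop:spread}(a) works over $\CC[\![t]\!]$. It exhibits $\mathfrak Y$ as the pull-back of a flat family $\Xx\to S$ along a generic formal arc $\tau$. The general fiber of this family is smooth, as in Lemma~\ref{lem:fiber}(a). Choose a nonzero $h\in\cO_{S,0}$ which vanishes off $S^\circ$, and an integer $N\geq2$ larger than the order of $h(\tau)$. By Artin approximation \cite{Ar68}, $S$ contains a convergent arc congruent to $\tau$ modulo $t^N$. Pulling back along it gives a family $\Xx'\to\Delta$ which agrees with $\mathfrak Y$ modulo $t^2$, and whose fibers over small $t\neq0$ belong to the complex type.

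The congruence shows that $\Xx'$ is regular along the central fiber, and that this fiber has normal crossings. It also identifies the two log special fibers. Indeed, let $I_a$ be the ideals of the components, and $m_a$ their multiplicities. The log special fiber is encoded by the maps $I_a/tI_a\to\cO/t$ and $\bigotimes(I_a/tI_a)^{\otimes m_a}\to(t)/(t^2)$, and $t^2\in tI_a$. Finally, $\Xx'_{\log}\to\Delta_{\log}$ is a fiber bundle, because $\Xx'\to\Delta$ is proper, log smooth and exact \cite[5.1]{NO}.
\end{proof}

In particular, the fiber of $\mathfrak Y_{0,\log}$ is independent of the model up to homeomorphism. This answers the last question of \cite{AT} at the level of fibers, for proper spaces.

\section{Log geometry and K\"ahler metrics}\label{s:kahler}

\begin{prop}\label{prop:kahler}
Let $\Xx\to S$ be a projective spread of a smooth, proper, connected $X$. Every neighborhood of $0$ contains a nonempty open subset of $S^\circ$ over which the fibers are K\"ahler.
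\end{prop}

By \cite{KS}, it suffices to find K\"ahler fibers arbitrarily close to $0$. We restrict to an arc through $0$ which meets $S^\circ$, and apply resolution of singularities and semistable reduction \cite{KKMS}. These operations involve only finite base changes and projective morphisms, so the central fiber stays projective.

We may thus assume that $f\colon\Xx\to\Delta$ is a proper map from a manifold, smooth over $\Delta\setminus0$, whose central fiber $Y=\bigcup Y_a$ is a reduced projective divisor with simple normal crossings. We will show that $X_t$ is K\"ahler for small real $t>0$. The letter $C$ denotes constants independent of $t$.

\subsection{Real classes near the limit}

Let $\pi\colon\Xx_{\log}\to\Xx$ be the Kato--Nakayama space. It is a manifold with corners. Where $t=z_1\cdots z_k$, it is obtained by passing to polar coordinates in $z_1,\dots,z_k$. Let $F$ be its fiber over the end of the positive real axis in $\Delta_{\log}$. By \cite{NO}, the space $H=H^2(F,\RR)$ is identified with $H^2(X_t,\RR)$ for $t>0$.

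We use the following facts, due to Steenbrink \cite{Ste} and to Guill\'en and Navarro Aznar \cite{GN}. They need only the projectivity of $Y$; see \cite[Ch.~11]{PS} or \cite[\S2]{Che}. The sheaf $\Hh=R^2f_*\cO_\Xx$ is locally free and commutes with base change. It is the quotient of the canonical extension of the cohomology bundle by the Hodge subbundle $F^1$. The space $H$ carries a limit mixed Hodge structure $(W,F_0^\bullet)$. The logarithm of monodromy $N$ has type $(-1,-1)$, and $N^k\colon{\rm Gr}^W_{2+k}\to{\rm Gr}^W_{2-k}$ is bijective for all $k\geq 0$.

\begin{lemma}\label{lem:inverse}
Fix a norm on $H$ and a frame of $\Hh$. For small $t>0$, the real linear map $H\to H^2(X_t,\cO)$ has a right inverse of norm $O(|\log t|^C)$.
\end{lemma}

\begin{proof}
This is the rescaling argument from the theory of nilpotent orbits (compare \cite{Che}). Put $y=-\log t/2\pi$. Up to the sign of $N$, in the standard trivialization of the canonical extension our map is
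\[
 h\longmapsto e^{-iyN}h\ \bmod F^1_t,\qquad\text{where } F_t^\bullet=F_0^\bullet+O(t).
\]
Choose a real grading $\Theta$ of $W$ with $[\Theta,N]=-2N$, and put $g=y^{\Theta/2}$. Then $ge^{-iyN}g^{-1}=e^{-iN}$. Since $t=e^{-2\pi y}$, the filtration $gF_t^\bullet$ tends to the filtration $\widehat F^\bullet$ induced by $F_0^\bullet$ on ${\rm Gr}^WH\simeq H$.

The Lefschetz decomposition for $N$ writes $({\rm Gr}^WH,\widehat F^\bullet,N)$ as a direct sum. Each summand is a pure Hodge structure tensored with a symmetric power of the split limit structure of the Tate curve. Hence $e^{\pm iN}\widehat F^\bullet$ is a pure Hodge structure of weight $2$, and $H\to H_\CC/e^{iN}\widehat F^1$ is onto. It follows that the maps $e^{-iN}\colon H\to H_\CC/gF_t^1$ have bounded right inverses for small $t$. Our map differs from these by $g$ and $g^{-1}$, whose norms are polynomial in $y$.
\end{proof}

Let $\cO^{\log}$ be the sheaf on $\Xx_{\log}$ generated by $\pi^{-1}\cO_\Xx$ and the branches of the $\log z_j$ \cite{KN}. We have
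\begin{equation}\label{eq:olog}
 H^2(F,\cO^{\log}|_F)=\Hh_0[\log t],
\end{equation}
where $\Hh_0$ is the stalk at $0$. Indeed, the fiber of $F\to Y$ over a point $x$ is a torus of dimension $k-1$. On it, $\cO^{\log}$ is the local system $\cO_{\Xx,x}[\log t][\log z_2,\dots,\log z_k]$, and the monodromy translates the last $k-1$ variables independently. Its cohomology is $\cO_{\Xx,x}[\log t]$, in degree zero. Proper base change gives \eqref{eq:olog}.

\subsection{Construction of the metric}

Let $\omega_0$ be a Hermitian metric on $\Xx$. Put $u_a=\log\|s_a\|^2$, where $s_a$ is the canonical section of $\cO(Y_a)$, endowed with a smooth metric. Then
\[
 \omega_{\log}=\omega_0+\sum_a i\partial u_a\wedge\bar\partial u_a
\]
is a Hermitian metric on the logarithmic tangent bundle.

Fix finitely many local holomorphic frames of $T_{\Xx/\Delta}(-\log Y)$. We call a family of functions on open subsets of the $X_t$ \emph{negligible} if the functions, and their first two derivatives along these frames and their conjugates, are $O(t|\log t|^C)$. These vector fields kill $t$, and they preserve both $\cO^{\log}$ and the smooth functions on $\Xx_{\log}$. Also $\log z_j=O(|\log t|)$ on $X_t$. So a section of either sheaf, multiplied by a constant of size $O(t|\log t|^C)$, is negligible on compact subsets of its domain. A negligible function $\psi$ satisfies $\pm\ddb\psi\leq Ct|\log t|^C\omega_{\log}$.

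\begin{proof}[Proof of Proposition~\ref{prop:kahler}]
Embed $Y$ in a projective space. Cover $Y$ by finitely many small Stein open sets $U_\alpha\subseteq\Xx$. On each of them, lift the homogeneous coordinates of the embedding to a vector of holomorphic functions $w_\alpha$. Lift the transition functions to $g_{\alpha\beta}=g_{\beta\alpha}^{-1}$. Near $Y$ we then have
\[
 w_\alpha\equiv g_{\alpha\beta}w_\beta \pmod t,\qquad g_{\alpha\beta}g_{\beta\gamma}g_{\gamma\alpha}=\exp(tb_{\alpha\beta\gamma}),
\]
where $b$ is a holomorphic $2$-cocycle. Put $\phi_\alpha=\log\|w_\alpha\|$. The functions $\phi_\alpha-\phi_\beta-\log|g_{\alpha\beta}|$ are negligible. The map $([w_\alpha],t)$ is an immersion along $Y$. So, after shrinking the cover, $\ddb\phi_\alpha\geq c\,\omega_0$ on $X_t$ for some $c>0$ and all small $t$.

We now pass to a sufficiently fine finite cover of a neighborhood of $F$ in $\Xx_{\log}$, and keep the same indices. Choose real locally constant cocycles $c_j$ representing a basis of $H$, and holomorphic cocycles $e_l$ representing a frame of $\Hh$. By \eqref{eq:olog}, there are $1$-cochains $h_0,h_j$ with values in $\cO^{\log}$ such that
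\[
 b=\sum_l\beta_le_l+\delta h_0,\qquad c_j=\sum_lP_{jl}e_l+\delta h_j,
\]
with $\beta_l\in\CC\{t\}$ and $P_{jl}\in\CC\{t\}[\log t]$. For small $t>0$, the cover contains $X_t$, and $(P_{jl})$ is the matrix of $H\to H^2(X_t,\cO)$. By Lemma~\ref{lem:inverse}, there are real numbers $x_j=O(t|\log t|^C)$ with $i\sum_jx_jP_{jl}=t\beta_l$ for all $l$. On $X_t$ we obtain
\[
 tb=i\sum_jx_jc_j+\delta h,\qquad h=th_0-i\sum_jx_jh_j .
\]
The cochain $h$ is holomorphic, and it is negligible after shrinking the cover. Taking real parts shows that $p_{\alpha\beta}=\log|g_{\alpha\beta}|-{\rm Re}\,h_{\alpha\beta}$ is a cocycle of pluriharmonic functions.

Consequently $\phi_\alpha-\phi_\beta-p_{\alpha\beta}$ is a negligible cocycle. A smooth partition of unity on $\Xx_{\log}$ writes it as $\psi_\alpha-\psi_\beta$, with $\psi_\alpha$ negligible. The forms $\ddb(\phi_\alpha-\psi_\alpha)$ glue to a closed real $(1,1)$-form $\omega_1$ on $X_t$, and
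\[
 \omega_1\geq c\,\omega_0-Ct|\log t|^C\omega_{\log}.
\]
It remains to absorb the error term. On $X_t$ we have $u_a=O(|\log t|)$, and $\ddb u_a$ is the restriction of a smooth form on $\Xx$. Thus $\ddb(u_a^2)\geq2i\partial u_a\wedge\bar\partial u_a-C|\log t|\,\omega_0$. For small $t$ this gives
\[
 \omega_1+t^{1/2}\sum_a\ddb(u_a^2)\ \geq\ \big(t^{1/2}-Ct|\log t|^C\big)\,\omega_{\log}\ >\ 0 .\qedhere
\]
\end{proof}

\section{Comparison of analytic subsets}\label{s:comparison}

Let $X$ be as in Theorem~\ref{thm:main}, and fix a projective spread $(\Xx\to S,\tau)$. For $n,m\geq0$, let $\Pp=\Pp_{n,m}$ be the product of the $n$-fold fiber power of $\Xx$ over $S$ with $(\PP^1)^m$. Its rigid fiber is $\Pp_\tau=X^n\times(\PP^1)^m$.

\subsection{Cycle spaces}

The map $\Xx\to S$ need not be a K\"ahler morphism. The following weaker property suffices to bound cycles, and it holds over a neighborhood of $0$ which does not depend on $n$ and $m$.

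\begin{lemma}\label{lem:tame}
After shrinking $S$, there is a smooth map $\Phi\colon\Xx\to\PP^N$ such that $\Omega=\Phi^*\omega_{\rm FS}$ satisfies $\Omega(v,Jv)>0$ for every nonzero Zariski tangent vector $v$ to a fiber.
\end{lemma}

\begin{proof}
Extend a closed embedding $X_0\to\PP^N$ to holomorphic maps $\Phi_\alpha$ on finitely many charts. Embed $\PP^N$ in a Euclidean space, with a tubular retraction $r$. For a partition of unity $\rho_\alpha$, put $\Phi=r(\sum\rho_\alpha\Phi_\alpha)$. The $\Phi_\alpha$ agree on $X_0$, and their differentials agree on its Zariski tangent spaces. So $d\Phi=d\Phi_\alpha$ on these spaces, and the inequality holds over $0$. By compactness, it holds nearby.
\end{proof}

We normalize $\omega_{\rm FS}$ to be integral. On $\Pp$ we write $\Omega$ for the sum of the pull-backs of $\Omega$ and of $\omega_{\rm FS}$ from the factors. The \emph{degree} of a $k$-cycle $c$ in a fiber is the integer $\int_c\Omega^k$. It is continuous on the relative Barlet space \cite{BM}, hence locally constant. Let $C=C_{n,m,k,e}$ be the space of nonzero effective $k$-cycles of degree $e$ in the fibers of $\Pp\to S$. The incidence relation $\{(x,c):x\in|c|\}$ is closed analytic in $\Pp\times_SC$.

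\begin{lemma}\label{lem:proper}
The map $C\to S$ is proper.
\end{lemma}

\begin{proof}
On a complex $k$-plane tangent to a fiber, write $\Omega=\omega+\theta+\bar\theta$, with $\omega$ of type $(1,1)$ and $\theta$ of type $(2,0)$. Then $\omega>0$. Each form $\omega^{k-2j}\wedge\theta^j\wedge\bar\theta^j$ is non-negative, so $\Omega^k\geq\omega^k$. Over a compact subset of $S$, cycles of degree $e$ therefore have bounded volume. By Bishop's theorem, a closed set of cycles with bounded volume and with supports in a fixed compact set is compact \cite{BM,Fuj}.
\end{proof}

For a point $c\in C(K)$ above $\tau$, let $|c|\subseteq\Pp_\tau(K)$ be the set of points incident to $c$.

\begin{lemma}\label{lem:cycles}
The closed analytic subsets of $\Pp_\tau$ are exactly the finite unions of sets $|c|$.
\end{lemma}

\begin{proof}
The set $|c|$ is the rigid fiber at $c$ of the incidence relation, so it is closed analytic. Conversely, write a closed analytic subset as $Z=\Zz_{\tau'}$, with $\Zz\subseteq\Pp\times_ST'$ as in Proposition~\ref{prop:spread}(b). Let $B'$ be a compact subanalytic neighborhood of the center of $\tau'$.

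For $b\in B'$, let $Z_{b,k}$ be the union of the $k$-dimensional irreducible components of $\Zz_b$. These sets form a bounded family, definable in $\RR_{\rm an}$. By uniform finiteness and the Cauchy--Crofton formula, their volumes are bounded. Hence their degrees are bounded too. So there are integers $D$ and $e$ such that, for every $b\in B'$, the set $\Zz_b$ is the union of the supports of at most $D$ cycles of degree at most $e$. Only finitely many spaces $C$ are involved, and they are proper over $S$. The statement therefore transfers to $b=\tau'$.
\end{proof}

Finally, we fix a locally finite partition of each $C$ into connected, smooth, Zariski locally closed \emph{strata}. We require that over each stratum the supports either form a smooth proper family or are all singular. Such a partition exists by generic smoothness and induction on the dimension.

\subsection{Saturation}

Consider the following countable language. Its sorts are $\Xx$, $\PP^1\times S$, and all the spaces $C$. Its relations are the incidence relations, the strata, the point $\infty\in\PP^1$, and the graphs of addition and multiplication on $\PP^1\setminus\infty$. All sorts are proper over $S$, and all relations are constructible. Taking fibers gives a structure $\MM_s$ for each $s\in S$. Taking $K$-points above $\tau$ gives a structure $\MM_\tau$.

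Every formula defines a constructible subset of a fiber product of sorts, whose fibers are the sets it defines in $\MM_s$ and in $\MM_\tau$. Applying Lemma~\ref{lem:generic} to the countably many sentences, we find that
\begin{equation}\label{eq:equiv}
 \MM_s\text{ and }\MM_\tau\text{ are elementarily equivalent for very general }s\in S.
\end{equation}

Fix a compact subanalytic neighborhood $B$ of $0\in S$. Then $\MM_s$, for $s\in B$, is definable in the o-minimal structure $\RR_{\rm an}$, and $\MM_\tau$ is definable in $R$. Below, $\dim$ is the o-minimal dimension. An \emph{$\MM$-set} is a set defined in one of our structures $\MM$ by a formula of our language, with parameters.

\begin{prop}\label{prop:sat}
The structures $\MM_s$, for $s\in B$, and $\MM_\tau$ are $\cont$-saturated. That is, any family of fewer than $\cont$ $\MM$-sets with the finite intersection property has a common point.
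\end{prop}

\begin{proof}
\textbf{Step (1).} In $\RR_{\rm an}$ or in $R$, a nonempty definable set of dimension $d$ is not a union of fewer than $\cont$ definable subsets of smaller dimension.

This is clear for $d=0$. For $d>0$, we may assume that the set is an open box. Each of the smaller subsets meets all but finitely many of the slices $x_1=a$ in dimension less than $d-1$. Intervals in $\RR$ and in $R$ have cardinality $\cont$, so one slice works for all the subsets at once. We conclude by induction.

\textbf{Step (2).} Define the \emph{multiplicity} of a nonempty $\MM$-set $D$ as the supremum of the numbers of pairwise disjoint $\MM$-subsets of $D$ of dimension $\dim D$. We claim that it is finite.

Let $D$ be defined by a formula $\varphi$. In $\MM_s$, all $\MM$-sets are constructible. So the multiplicity of $D$ is at most the number of top-dimensional irreducible components of its closure. This number has a bound $N$ which depends only on $\varphi$, and not on $s\in B$ or on the parameters. Indeed, the constructible set attached to $\varphi$ is a finite union of differences of closed analytic sets, and the number of irreducible components of the fibers of a proper map is bounded over compact sets. (The latter follows from normalization, Stein factorization and induction on the dimension of the base.)

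Now fix formulas $\psi_0,\dots,\psi_N$. We have just shown the following: for all $s\in B$ and all parameters, these formulas do not define pairwise disjoint subsets of full dimension in a nonempty set defined by $\varphi$. Since dimension is definable in families, this is a first-order statement in $\RR_{\rm an}$. It transfers to $s=\tau$, so the bound $N$ also holds in $\MM_\tau$.

\textbf{Step (3).} Let $(D_j)$ be a family as in the statement. Among its finite intersections choose one, $D$, of least dimension $d$, and subject to this of least multiplicity. For every $j$, the set $D\cap D_j$ has dimension $d$ and the same multiplicity as $D$. Hence $\dim(D\setminus D_j)<d$. By Step (1), the sets $D\setminus D_j$ do not cover $D$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proof}

By Proposition~\ref{prop:kahler} and Baire's theorem, we can choose a very general $s\in B\cap S^\circ$ such that $M=X_s$ is K\"ahler. Then \eqref{eq:equiv} holds, and $X$ and $M$ have the same plurigenera by Lemma~\ref{lem:fiber}(b). The manifold $M$ belongs to the complex type of $X$, so property (4) follows from Proposition~\ref{prop:betti}.

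The structures $\MM_\tau$ and $\MM_s$ are elementarily equivalent, $\cont$-saturated, and of cardinality $\cont$. A back-and-forth construction of length $\cont$ therefore gives an isomorphism
\[
 \sigma\colon\MM_\tau\longrightarrow\MM_s.
\]
On the sort $\Xx$ it is a bijection $X(K)\to M$. On the sort $\PP^1\times S$ it is a field isomorphism $\iota$. It preserves incidence, so it carries $|c|$ onto $|\sigma(c)|$. On both sides the closed analytic subsets are the finite unions of supports, by Lemma~\ref{lem:cycles}. This proves (1).

For (2) and (3), we may assume that $Z$ is irreducible. Then $Z=|c|$ for some $c\in C(K)$. The point $c$ lies in a unique stratum $\Sigma$, and $\sigma(c)\in\Sigma$ as well. Choose $\Zz\subseteq\Pp\times_ST'$ and $\tau'$ as in Proposition~\ref{prop:spread}(b). Pull $\Zz$ back to the locus of $(\tau',c)$ in $T'\times_SC$, and pass to the reduction. The result is a projective spread of $Z$. By Lemma~\ref{lem:generic}, its general fiber is the support of a cycle in $\Sigma$. By Lemma~\ref{lem:fiber}(a) and the choice of the strata, $Z$ is smooth if and only if $\sigma(Z)=|\sigma(c)|$ is.

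Suppose that they are smooth. We have shown:
\begin{equation}\label{eq:family}
\parbox{0.8\textwidth}{$\sigma(Z)$ and the general fibers of a projective spread of $Z$ are members of one smooth proper family over a connected manifold $\Sigma$.}
\end{equation}
So $\sigma(Z)$ belongs to the complex type of $Z$, and (3) follows from Corollary~\ref{cor:pi1}.

All K\"ahler members of such a family have the same Hodge numbers. Indeed, by semicontinuity their Hodge numbers are at least the general ones. In each degree they add up to the Betti number, while the general ones add up to at least that much. Now $\sigma(Z)$ is K\"ahler, being a submanifold of $M^n\times\PP^1(\CC)^m$. By Proposition~\ref{prop:kahler} and Lemma~\ref{lem:fiber}(b), the spread of $Z$ has general fibers which are K\"ahler and have the Hodge numbers of $Z$. This proves (2). \qed

\section{Applications and open questions}\label{s:appl}

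\subsection{Morphisms and meromorphic functions}

In characteristic zero, a proper bijective morphism from a reduced space to a smooth one is an isomorphism, both in complex and in rigid geometry. So a map between the points of smooth proper spaces is a morphism exactly when its graph is closed analytic. Similarly, the meromorphic functions on $X$ are the irreducible closed analytic subsets of $X\times\PP^1$, other than $X\times\infty$, whose projection is bijective over a dense Zariski open subset of $X$. Theorem~\ref{thm:main} thus gives the following.

\begin{cor}\label{cor:maps}
The bijection $\sigma$ identifies the morphisms between smooth closed subspaces of powers of $X$ with the holomorphic maps between the corresponding manifolds. In particular, ${\rm Aut}(X)\simeq{\rm Aut}(M)$. The fields of meromorphic functions on $X$ and on $M$ are isomorphic, compatibly with $\iota$.
\end{cor}

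\subsection{The decomposition theorem}

We recall the complex statement \cite{Bea}. A compact K\"ahler manifold with $c_1=0$ in real cohomology has a finite \'etale cover $A\times\prod Y_j$. Here $A$ is a torus, and each $Y_j$ is simply connected and of one of the two types in Theorem~\ref{thm:BB}. Moreover, a K\"ahler deformation of a factor of symplectic type is again of that type.

\begin{proof}[Proof of Theorem~\ref{thm:BB}]
By Lemma~\ref{lem:fiber}, the general fiber of a projective spread of $X$ has torsion canonical bundle. Some general fibers are K\"ahler, so their fundamental group has a free abelian normal subgroup of finite index. By Proposition~\ref{prop:covers}(b), we may replace $X$ by a finite \'etale cover and assume that this fundamental group is free abelian. Let $M$ and $\sigma$ be given by Theorem~\ref{thm:main}. Then $M$ is K\"ahler, $c_1(M)=0$ in real cohomology, and $\pi_1(M)$ is free abelian.

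Let $p\colon A\times Y\to M$, with $Y=\prod Y_j$, be a decomposition. We first make its factors visible inside $M$. The cover is Galois, with some group $G$. The action of $G$ is diagonal, because $A$ is the Albanese torus of $A\times Y$ and ${\rm Aut}(Y)$ is discrete. Since $\pi_1(M)$ is abelian, $G$ acts on $A$ by translations. An element acting trivially on $A$ lifts to an element of finite order of $\pi_1(M)$, so it is trivial. After dividing $A$ by the subgroup which acts trivially on $Y$, we may assume that $G$ acts faithfully on both factors. Choose $y\in Y$ with trivial stabilizer. Then $p$ embeds $A\times\{y\}$ and $\{0\}\times Y$ in $M$. We may therefore regard $A$ and the $Y_j$ as submanifolds of $M$.

Put $A'=\sigma^{-1}(A)$ and $Y_j'=\sigma^{-1}(Y_j)$. These are smooth connected closed subspaces of $X$. By Corollary~\ref{cor:maps}, the group law of $A$ makes $A'$ an abeloid variety, and $p$ corresponds to a morphism
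\[
 p'\colon A'\times\prod Y_j'\longrightarrow X,
\]
all of whose fibers have exactly $|G|$ points. A finite surjection between smooth connected spaces is flat. As the number of points in the fibers is constant, $p'$ is \'etale.

By Theorem~\ref{thm:main}(2) and (3), $Y_j'$ has the Hodge numbers of $Y_j$ and trivial \'etale fundamental group. By \eqref{eq:family} and Proposition~\ref{prop:kahler}, over a nonempty open set the fibers of a spread of $Y'_j$ are K\"ahler deformations of $Y_j$. They are simply connected with $c_1=0$, so they have trivial canonical bundle. They are of symplectic type if $Y_j$ is. These conditions on the forms are constructible, so they hold on the general fiber. Lemma~\ref{lem:fiber}(c) now shows that $Y_j'$ is of the same type as $Y_j$.
\end{proof}

\subsection{Examples and open questions}

The hypothesis of projective reduction cannot be dropped from Theorem~\ref{thm:main}. The Betti realization of the non-archimedean Hopf surface has fiber $\mathbf S^1\times\mathbf S^3$ \cite{AT}, which is not the homotopy type of a K\"ahler manifold. In the other direction, our construction does not produce all compact K\"ahler manifolds. Those it produces have a projective specialization, and Voisin \cite{Voi} found K\"ahler manifolds which have none.

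We close with two questions that our method does not settle.

\begin{question}
Can $M$ and $\iota$ be chosen so that there is an $\iota$-semilinear tensor equivalence between coherent sheaves on $X$ and coherent sheaves on $M$?
\end{question}

The missing ingredient is an analog of Lemma~\ref{lem:proper} for moduli of sheaves.

\begin{question}
Is $M$ always deformation equivalent to a projective manifold?
\end{question}

This is a form of the Kodaira problem for rigid spaces, close to a problem raised in \cite[\S1]{Ach}.

\end{document}
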